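# Motivic Haar measure and the Behrend–Dhillon conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Behrend and Dhillon conjectured that the motivic Tamagawa number of a split simply connected group over a curve is 1. We prove this for every such group and every curve over an algebraically closed field of characteristic zero, and over many non-closed fields. The starting point is Gordon's motivic Haar measure. As a by-product, $SL_1(A)$ is stably rational for every central simple algebra $A$ of degree 5 in characteristic zero.

## 1. Introduction

All fields have characteristic zero, except the value field $\Phi$ of §4. Let $C$ be a smooth projective geometrically connected curve of genus $g$ over a field $k$. Let $G$ be a split simply connected semisimple group, with invariant degrees $d_1,\dots,d_r$.

Put $\mathbb L=[\mathbb A^1]$, and let $\widehat{\mathcal M}_k$ be the dimensional completion of $\mathcal M_k=K_0(\mathrm{Var}_k)[\mathbb L^{-1}]$. Let $\widehat{\mathcal M}^G_k$ be its quotient by the *torsor relations* $[P]=[Y][G]$, for $G$-torsors $P\to Y$. We divide by the closed ideal they generate, so that the relations pass to the infinite sums defining classes of stacks. Set
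$$Z(C,z)=\sum_{n\ge0}[\mathrm{Sym}^nC]z^n,\qquad v=\mathbb L^{(g-1)\dim G}\prod_{i=1}^rZ(C,\mathbb L^{-d_i}).$$
The main conjecture of Behrend and Dhillon [BD] is that $[\mathrm{Bun}_G]=v$ in $\widehat{\mathcal M}^G_k$.

**Previous results.** The conjecture is proved in [BD] for $G=SL_n$ and for $C=\mathbb P^1$. Its realizations are known for all $G$:

- point counts over finite fields, by Harder [Ha2];
- Betti and Hodge numbers, by Atiyah–Bott [AB] and Teleman [Te] (see [LS] for reductive groups);
- $\ell$-adic cohomology, by Heinloth–Schmitt [HS] and Gaitsgory–Lurie [GL].

Hoskins and Pepin Lehalleur [HP] computed the Voevodsky motive of the stack of vector bundles. To my knowledge, the identity in the Grothendieck ring was not known for any simple group other than $SL_n$ when $g>0$.

Let $S(G)$ be the set of torsion primes of $G$. It contains 2 if $G$ has a simple factor other than $SL_n$ or $Sp_{2n}$. It contains 3 if there is a factor $F_4,E_6,E_7$ or $E_8$, and 5 if there is a factor $E_8$.

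**Theorem A.** *Suppose that $C(k)\ne\emptyset$ and that $k$ contains the $p$-th roots of unity for all $p\in S(G)$. Then*
$$[\mathrm{Bun}_G]=\mathbb L^{(g-1)\dim G}\prod_{i=1}^rZ(C,\mathbb L^{-d_i})\quad\text{in }\widehat{\mathcal M}^G_k.$$

The hypotheses are automatic when $k$ is algebraically closed. For $Sp_{2n}$ the torsor relations are trivial, so the formula holds in $\widehat{\mathcal M}_k$ itself. I do not treat positive characteristic, fields or curves violating these hypotheses, or the variant in [BD] for groups that are not simply connected.

**Theorem B.** *For every central simple algebra $A$ of degree 5 over a field of characteristic zero, the variety $SL_1(A)$ is stably rational.*

Rationality is classical in degrees at most 3. I have not found Theorem B in the literature.

**Method.** Gordon [Go] extends motivic measure from arcs to Laurent series points using an invariant volume form. She deduces translation invariance from the change of variables formula. In §3 we apply this idea to $G/U$. We show that Borel reductions of large degree equidistribute for the resulting measure. Translation invariance then shows that all generically trivial bundles have asymptotically the same class of reductions. This replaces the residue of the Eisenstein series in the Langlands–Harder argument.

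Bundles over the residue fields of $\mathrm{Bun}_G$ need not be generically trivial. In §§4–6 we show that the torsor relations remove this obstruction.

## 2. Conventions

For a variety $S$ over a field $K\supset k$, let $\mathcal M_S=K_0(\mathrm{Var}_S)[\mathbb L^{-1}]$. We use three subgroups of $\mathcal M_S$:

- $F_m$ is spanned by the classes $[Y]\mathbb L^{-n}$, where $Y\to S$ has fibres of dimension at most $m+n$.
- $I$ is the ideal of $G$-torsor relations.
- For $Z\to S$ locally of finite type, $J_Z$ is the ideal generated by the $S$-varieties that admit an $S$-morphism to $Z$.

Noetherian induction gives the following.

**Spreading out.** If $a\in\mathcal M_S$ satisfies $a_s\in I+J_{Z_s}+F_m$ at every scheme point $s$, then $a\in I+J_Z+F_m$. The same holds with any of the summands omitted.

Pushforward to $K$ preserves $I$ and sends $F_m$ into $F_{m+\dim S}$. A variety whose class lies in $F_m$ has dimension at most $m$, as its virtual Poincaré polynomial shows.

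A finite type stack with affine stabilizers is stratified by quotients $S/GL_n$, of class $[S]/[GL_n]$. The smooth stack $\mathrm{Bun}_G$ has finite type open substacks whose complements have arbitrarily large codimension. Its class is the limit of their classes [BD].

## 3. Borel reductions and Haar measure

No torsor relations are used in this section.

Fix $x\in C(k)$ with uniformizer $t$, and put $C^\circ=C\setminus\{x\}$. Fix opposite Borel subgroups $B=TU$ and $TU^-$, and put $X=G/U$. The torus $T$ acts on $X$ on the right. For $\lambda=\sum\lambda_i\alpha_i^\vee$, put $|\lambda|=\sum\lambda_i$. We write $\lambda\to\infty$ if $\langle\alpha_i,\lambda\rangle\to\infty$ for every simple root $\alpha_i$.

For $\lambda$ regular dominant, let $\mathcal A_\lambda$ classify $B$-bundles whose induced $T$-bundle is identified with $\mathcal O(-\lambda x)$. Filtering $U$ by root groups shows that $\mathcal A_\lambda$ is an affine space of dimension
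$$D_\lambda=2|\lambda|+(g-1)\dim U.$$
Let $Y_\lambda(E)$ be the fibre of $\mathcal A_\lambda\to\mathrm{Bun}_G$ over $E$. Then
$$\dim Y_\lambda(E)\le D_\lambda+\dim\mathrm{Aut}(E).\tag{1}$$

For $\gamma\in G(K((t)))$, let $E_\gamma$ be the bundle obtained by gluing trivial bundles on $C_K^\circ$ and on the formal disc at $x$. For fields $K'\supset K$,
$$Y_\lambda(E_\gamma)(K')=\{\phi:C^\circ_{K'}\to X\ \mid\ \gamma^{-1}\phi\,t^\lambda\in X(K'[[t]])\}.$$
Write $Y_\lambda=Y_\lambda(E_1)$ and $c_\lambda=\mathbb L^{-D_\lambda}[Y_\lambda]$.

Let $X_m$ be the scheme of $m$-jets of $X$. Define $j_m:Y_\lambda\to X_m$ by taking the jet of $\phi\,t^\lambda$. For a constructible set $A\subset X_m$, or the set of arcs above it, put $\mathrm{vol}(A)=[A]/[X_m]$. The denominator is a monic polynomial in $\mathbb L$, so it is invertible in the completion.

### Equidistribution

Write $Z(C^\circ,z)^{-1}=\sum a_nz^n$.

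**Lemma 3.1.** *Let $N\ge1$. Let $\mathcal V$ be a rank two bundle on $C_K$ whose quotient line bundles all have degree at least $N+m+2g$. Put $h=\deg\mathcal V+2(1-g)-2(m+1)$. The nowhere vanishing sections with a prescribed nonvanishing $m$-jet at $x$ form a variety of dimension $h$, with class*
$$\mathbb L^h\sum_{n\le N}a_n\mathbb L^{-2n}\pmod{F_{h-N}}.$$

*Proof.* By Serre duality, $H^1(\mathcal V(-D))=0$ whenever $\deg D\le N+m+1$. So the sections with the given jet that vanish on a given divisor of degree $n\le N$ in $C^\circ$ form an affine space of dimension $h-2n$. The dimension claim follows from the cases $n=0,1$.

Stratify sections by their zero divisors and iterate. The required class becomes
$$\sum_{j\ge0}(-1)^j\,[\{(D_1,\dots,D_j,\sigma): D_i>0,\ \sigma|_{D_1+\dots+D_j}=0\}],$$
where $\sigma$ has the given jet. The terms of total degree $n\le N$ sum to $a_n\mathbb L^{h-2n}$. The other terms are quasi-finite over the locus of sections having at least $N$ zeros. That locus has dimension at most $N+(h-2N)$. ∎

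**Lemma 3.2.** *Fix $m$ and a coweight $\nu$. As $\lambda\to\infty$,*
$$\mathbb L^{-D_{\lambda+\nu}}[\{\phi\in Y_{\lambda+\nu}:j_m\phi\in A\}]-c_\lambda\,\mathrm{vol}(A)\longrightarrow0,$$
*uniformly in the field $K$ and the constructible set $A\subset(X_m)_K$.*

*Proof.* For $\xi\in X_m(K)$, put $f_\lambda(\xi)=\mathbb L^{-D_\lambda}[j_m^{-1}(\xi)]$. Fix $N\ge1$ and put $b=N+m+2g$.

Let $P_i$ be the minimal parabolic for $\alpha_i$. The map $\pi_i:X\to G/[P_i,P_i]$ is the complement of the zero section in a rank two vector bundle. The cocharacter $\alpha_i^\vee$ acts trivially on the base and by scalar multiplication on the fibres.

Thus a point $\phi\in Y_\lambda$ consists of two pieces of data. The first is a map $\psi:C^\circ\to G/[P_i,P_i]$ with $\psi t^\lambda$ integral at $x$. The second is a nowhere vanishing section of the resulting bundle $\mathcal V_\psi$ on $C$, which has degree $d=\langle\alpha_i,\lambda\rangle$. Replacing $\lambda$ by $\lambda+\alpha_i^\vee$ leaves the space of maps $\psi$ unchanged and replaces $\mathcal V_\psi$ by $\mathcal V_\psi(x)$.

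The section gives an extension
$$0\to\mathcal O\to\mathcal V_\psi\to\mathcal O(dx)\to0.$$
Its class is the image of $\phi$ under $Y_\lambda\to\mathcal A_\lambda\to H^1(\mathcal O(-dx))$, and the second map is smooth.

Suppose $d>b$ and $\mathcal V_\psi$ has a quotient line bundle of degree at most $b$. The section maps nontrivially to it, so it is $\mathcal O(D)$ with $D\ge0$. The extension class then lies in
$$\ker\big(H^1(\mathcal O(-dx))\to H^1(\mathcal O(D-dx))\big).$$
These kernels sweep out a set of dimension at most $2b$, in a space of dimension $d+g-1$. So such $\phi$ contribute a term tending to zero to $f_\lambda$. The same holds for $f_{\lambda+\alpha_i^\vee}$.

Let $\Psi$ be the variety of those $\psi$ with jet $\pi_i(\xi)$ for which all quotient line bundles of $\mathcal V_\psi$ have degree at least $b$. By (1) and Lemma 3.1, $\dim\Psi+h\le D_\lambda+\dim G$. Hence, for large $\lambda$,
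$$f_\lambda(\xi)\equiv\mathbb L^{h-D_\lambda}[\Psi]\sum_{n\le N}a_n\mathbb L^{-2n}\pmod{F_{\dim G-N}}.$$
The right side depends only on $\pi_i(\xi)$. It also computes $f_{\lambda+\alpha_i^\vee}(\xi)$, because $h$ and $D_\lambda$ both increase by 2.

The group $G(K[t]/t^{m+1})$ acts transitively on $X_m(K)$ and is generated by its simple root subgroups $SL_2$. So every $\xi$ is joined to the base point $\xi_0$ by a chain of fibres of the $\pi_i$. It follows that $f_{\lambda+\nu}(\xi)\equiv f_\lambda(\xi_0)$ modulo $F_{\dim G-N}$, for $\lambda$ large independently of $K$ and $\xi$.

Spread this out and integrate over $A$. Comparing with the case $A=X_m$, $\nu=0$ proves the lemma. ∎

### Translation invariance

The Iwasawa decomposition gives $X(K((t)))=\bigsqcup_\nu X(K[[t]])t^{-\nu}$. For $\gamma\in G(K((t)))$, let $A_\nu$ be the set of arcs $\xi$ such that $\gamma^{-1}\xi t^{-\nu}$ is an arc.

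If $v_i$ is the highest vector of the $i$-th fundamental representation, this condition says that $\mathrm{ord}_t(\gamma^{-1}\xi v_i)=\nu_i$ for all $i$. Suppose $\gamma^{\pm1}$ have poles of order at most $n$ in these representations. Then $A_\nu$ is defined by $2n$-jets, and it is empty unless all $|\nu_i|\le n$.

**Lemma 3.3.** $\sum_\nu\mathbb L^{2|\nu|}\mathrm{vol}(A_\nu)=1$.

The left side is the Haar measure of $\gamma X(K[[t]])$. The proof is Gordon's argument, applied to $X$.

*Proof.* The variety $X$ has a $G$-invariant volume form $\omega$, on which $T$ acts by $2\rho$. So the automorphism $h_\nu(\xi)=\gamma^{-1}\xi t^{-\nu}$ of $X_{K((t))}$ satisfies $h_\nu^*\omega=t^{-2|\nu|}\omega$.

Take a Néron smoothening of the closure of its graph in $(X\times X)_{K[[t]]}$. Its arcs map bijectively onto $A_\nu$ and onto $h_\nu(A_\nu)$ under the two projections. The orders of the two Jacobians differ by $2|\nu|$. The change of variables formula [CNS] gives
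$$\mathrm{vol}(h_\nu A_\nu)=\mathbb L^{2|\nu|}\mathrm{vol}(A_\nu).$$
The sets $h_\nu A_\nu$ partition the arc space of $X$. ∎

**Proposition 3.4.** *Let $\mathfrak S\to\mathrm{Bun}_G$ be a morphism from a finite type stack with affine stabilizers. Suppose that the bundle at every field-valued point of $\mathfrak S$ has a $B$-reduction. Then*
$$\mathbb L^{-D_\lambda}[\mathfrak S\times_{\mathrm{Bun}_G}\mathcal A_\lambda]-c_\lambda[\mathfrak S]\longrightarrow0\quad\text{in }\widehat{\mathcal M}_k.$$

*Proof.* We may assume that $\mathfrak S$ is a variety. A bundle with a $B$-reduction is Zariski locally trivial. It is trivial on $C_K^\circ$ because $G$ is simply connected [Ha1]. So it is $E_\gamma$ for some $\gamma\in G(K(C))$. By Noetherian induction, the $\gamma$ can be chosen with pole orders bounded over $\mathfrak S$.

The variety $Y_\lambda(E_\gamma)$ is stratified by the sets $\{\phi\in Y_{\lambda+\nu}:\phi t^{\lambda+\nu}\in A_\nu\}$. Since $D_{\lambda+\nu}=D_\lambda+2|\nu|$, Lemmas 3.2 and 3.3 give $\mathbb L^{-D_\lambda}[Y_\lambda(E_\gamma)]-c_\lambda\to0$ uniformly over $\mathfrak S$. Now spread out. ∎

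### The constant term

**Proposition 3.5.** $c_\lambda\to v^{-1}$ *in* $\widehat{\mathcal M}_k$.

*Proof.* Apply Proposition 3.4 to $\mathrm{Bun}_{U^-}$, whose class is $\mathbb L^{(g-1)\dim U}$. Let $\mathcal Z_\lambda$ be the open part of the fibre product where the two reductions are generically transverse.

*The complement is negligible.* We can choose $\gamma\in U^-(K((t)))$. A non-transverse $\phi$ then lands in the complement $\partial$ of the big cell of $X$. The $m$-jets of arcs of $\partial$ have codimension at least $m+1$ in $X_m$ [DL, Lemma 4.3]. By Lemma 3.2, the non-transverse locus has dimension at most $D_\lambda-m+\text{const}$ for large $\lambda$. Here $m$ is arbitrary, so
$$c_\lambda-\mathbb L^{2(1-g)\dim U-2|\lambda|}[\mathcal Z_\lambda]\longrightarrow0.\tag{2}$$

*Local factors.* Put $C^\theta=\prod_i\mathrm{Sym}^{\theta_i}C$. Let $Z^\theta\to C^\theta$ be the open Zastava space [BFGM]. It classifies $U^-$-bundles with a generically transverse $B$-reduction, and the map records the divisor of non-transversality. The scheme $\mathcal Z_\lambda$ is the pullback of $Z^\lambda$ along
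$$\prod_i\big(H^0(\mathcal O(\lambda_ix))\setminus0\big)\to C^\lambda.$$

The fibre of $Z^\theta$ over a $K$-point $\sum\theta_y\,y$ is $\prod_yR_{K(y)/K}S^{\theta_y}$. Here $S^\theta$ is the intersection of two opposite semi-infinite orbits in the affine Grassmannian, at relative position $\theta$.

After a sufficiently regular translation, $S^\theta$ is the intersection of an Iwahori orbit with a semi-infinite orbit. Folded galleries therefore decompose it into products of copies of $\mathbb A^1$ and $\mathbb G_m$, independently of the field [PRS]. So its class is given by the Gindikin–Karpelevich point count (see [BFK]):
$$\sum_\theta[S^\theta]z^\theta=\prod_{\beta}\frac{1-\mathbb L^{|\beta|-1}z^\beta}{1-\mathbb L^{|\beta|}z^\beta},\tag{3}$$
where $\beta$ runs over the positive coroots.

*The Euler product.* Addition of divisors makes $\prod_\theta\mathcal M_{C^\theta}$ a ring. In it put $\zeta_{\beta,a}=\sum_n\mathbb L^{an}[\mathrm{Sym}^nC\to C^{n\beta}]$. Then
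$$\Big(\sum_\theta[Z^\theta]\Big)\prod_\beta\zeta_{\beta,|\beta|-1}=\prod_\beta\zeta_{\beta,|\beta|}.$$
Indeed, the fibre of either side over $\sum\theta_y\,y$ is a product of Weil restrictions $R_{K(y)/K}$ of varieties defined over $k$. Corresponding varieties have equal classes by (3), and the class of a Weil restriction depends only on the class of the variety. This is the multiplicativity of motivic Euler products [Bi].

Thus $\sum[Z^\theta]=H\prod_i\zeta_{\alpha_i^\vee,1}$, where
$$H=\sum_\theta H_\theta=\prod_{|\beta|\ge2}\zeta_{\beta,|\beta|}\prod_\beta\zeta_{\beta,|\beta|-1}^{-1}.$$
Each $H_\theta$ is a combination of varieties of total dimension at most $\frac32|\theta|$. Writing $\int$ for pushforward to $k$, we obtain
$$[\mathcal Z_\lambda]=\sum_{\theta\le\lambda}\mathbb L^{|\lambda-\theta|}\int_{(D_i)\in C^\theta}H_\theta\prod_i\big(\mathbb L^{h^0(\lambda_ix-D_i)}-1\big).$$
The $\theta$-term has dimension at most $2|\lambda|+r-|\theta|/2$. We may therefore pass to the limit termwise. Riemann–Roch gives
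$$\mathbb L^{-2|\lambda|}[\mathcal Z_\lambda]\longrightarrow\mathbb L^{r(1-g)}\,\frac{\prod_{|\beta|\ge2}Z(C,\mathbb L^{-|\beta|})}{\prod_\beta Z(C,\mathbb L^{-|\beta|-1})}.$$
The number of positive coroots of height $j$ is $\#\{i:d_i>j\}$. So the fraction equals $\prod_iZ(C,\mathbb L^{-d_i})^{-1}$. Combine this with (2). ∎

## 4. Covers and closed fields

Call a $K$-scheme $Z$, locally of finite type, a **cover** if $1\in I+J_Z+F_{-1}$ in $\mathcal M_K$. Taking powers then gives $1\in I+J_Z+F_{-N}$ for every $N$. Schemes with a rational point are covers. So are $G$-torsors, since $[G]\mathbb L^{-\dim G}\in1+F_{-1}$.

Call a field $\Omega\supset k$ **closed** if every cover over $\Omega$ has a rational point. In particular, $H^1(\Omega,G)=1$ for closed $\Omega$.

**Lemma 4.1.** *If $Z(\Omega)\neq\emptyset$ for every closed field $\Omega\supset K$, then $Z$ is a cover.*

*Proof.* We use a tower in the style of Merkurjev. The covering condition involves finitely many varieties. So it is preserved by base change, and it descends from a directed union of fields to some member. Also, every cover receives a map from a cover of finite type.

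Suppose $Z$ is not a cover, and let $Y$ be a cover of finite type. Then $Z_{K(y)}$ is not a cover for some $y\in Y$. Otherwise, spreading out over each variety mapping to $Y$ would give $J_Y\subset I+J_Z+F_{-1}$, and $Z$ would be a cover.

Adjoin such points transfinitely for all finite type covers over $K$, and repeat countably many times. The union is a closed field over which $Z$ is not a cover. So $Z$ has no point there. ∎

**Lemma 4.2.** *Let $\Omega$ be closed. There are a non-archimedean valued field $\Phi$ and, for each finite extension $M/\Omega$, a ring homomorphism $\chi_M:K_0(\mathrm{Var}_M)\to\Phi$ with the following properties.*

1. *The element $q=\chi_M(\mathbb A^1)$ satisfies $|q|=2^{[M:\Omega]}$, and $|\chi_M(Y)|\le|q|^{\dim Y}$.*
2. *If $Y(M)=\emptyset$, then $\chi_M(Y)=0$.*
3. *Let $Y,Y',P\to S$ be morphisms of quasi-projective $M$-varieties with $Y\times_SP\cong Y'\times_SP$ over $P$. Suppose $P(M')\to S(M')$ is onto for every closed $\Omega'\supset\Omega$ and every field factor $M'$ of $M\otimes_\Omega\Omega'$. Then $\chi_M(Y)=\chi_M(Y')$.*

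*Proof.* Let $\mathcal N\subset\mathcal M_\Omega$ be the ideal generated by $I$ and the varieties without rational points. Since $\Omega$ is closed, $1\notin\mathcal N+F_{-1}$. So
$$\|a\|=\inf\{2^m:a\in\mathcal N+F_m\}$$
is a non-archimedean ring seminorm with $\|1\|=1$. By [Be, Theorem 1.2.1], it dominates a nonzero multiplicative seminorm. This gives $\chi:\mathcal M_\Omega\to\Phi$ with $|\chi(a)|\le\|a\|$. Applying the bound to $\mathbb L^{\pm1}$ shows that $|\chi(\mathbb L)|=2$.

For quasi-projective $Y$, put $\chi_M(Y)=\chi(RY)$, where $R=R_{M/\Omega}$. If $Y_0\subset Y$ is closed, then $RY_0\sqcup R(Y\setminus Y_0)$ contains every rational point of $RY$. Hence $\chi_M$ is additive, and (1) and (2) follow.

For (3), let $s$ be a scheme point of $RS$. The fibre $(RP)_s$ is a cover by Lemma 4.1. The element $[(RY)_s]-[(RY')_s]$ annihilates $J_{(RP)_s}$, so it lies in $I+F_{-N}$ for every $N$. Now spread out. ∎

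We will use the following published results.

**(MS)** If $\mu_p\subset K$, then $H^2(K,\mathbb Z/p)$ is generated by symbols. Over any field, if $A$ has prime degree $p$, then $s$ is a reduced norm of $A$ if and only if $(s)\cup[A]=0$ [MS].

**(R)** The Rost invariant is compatible with homomorphisms of Dynkin index 1. For $SL_1(A)$ with $\deg A=p$, it is $s\mapsto(s)\cup[A]$ up to a factor prime to $p$. For the split simply connected groups $G_2,F_4,E_6,E_7$, it is killed by $2,6,6,12$ respectively and has trivial kernel [GMS, Ga].

**(Sp)** If $\mathrm{cd}_2K\le2$, then torsors under split spin groups over $K$ are trivial (Merkurjev; see [BP]).

**(E)** If $\mathrm{cd}_pK\le1$ for $p=2,3,5$, then $H^1(K,E_8)=1$ [Se, §4.4]. If $\mathrm{cd}_pK\le2$ for $p=2,3,5$, then a torsor under split $E_8$ that becomes trivial over a cyclic extension of degree 2, 3 or 5 is trivial [Gi1; Gi2, Ch. 9].

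## 5. A family of minimal nilpotent orbits

For $p=2,3,5$, let $\mathsf G$ be the split group in the table below. It contains a subgroup $H=(SL(V)\times SL(W))/\mu_p$ with $\dim V=\dim W=p$, where $SL(V)$ is generated by long root subgroups. Its Lie algebra is
$$\mathfrak g=\mathfrak{sl}(V)\oplus\mathfrak{sl}(W)\oplus\bigoplus_{i=1}^{p-1}\Lambda^iV\otimes R_i.$$
Let $O\subset\mathfrak g$ be the minimal nilpotent orbit, and put $e=\dim O$. Let $Z\subset\mathbb P(R_1)$ be the closed $SL(W)$-orbit, and let $Z^\times$ be the punctured cone over it.

| $p$ | $\mathsf G$ | $R_1$ | $Z$ | $e$ |
|---|---|---|---|---|
| 2 | $G_2$ | $\mathrm{Sym}^3W$ | $\mathbb P^1$ | 6 |
| 3 | $F_4$ | $\mathrm{Sym}^2W$ | $\mathbb P^2$ | 16 |
| 5 | $E_8$ | $\Lambda^2W$ | $\mathrm{Gr}(2,5)$ | 58 |

For $u\in\mathfrak g$, let $y(u)\in\mathfrak{sl}(V)$ and $w(u)\in V\otimes R_1$ be its components. Put
$$\mathcal X=GL(V)\times^{SL(V)}O,\qquad s:\mathcal X\to\mathbb G_m,\quad s[a,u]=\det a.$$
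Extend $y$ and $w$ to $\mathcal X$ by $GL(V)$-equivariance.

Let $\mathcal W$ be the smooth variety of pairs $(y,w)$ such that $y\in\mathfrak{sl}(V)$ is regular semisimple and $w=\sum e_i\otimes w_i$, where $(e_i)$ is an eigenbasis of $y$ and all $w_i\in Z^\times$.

**Lemma 5.1.** *The map $(y,w)$ is an open immersion from the locus of $\mathcal X$ where $y$ is regular semisimple into $\mathcal W$. The function $s$ extends regularly to $\mathcal W$, and the image is $\{s\ne0\}$. Every component of the divisor of $s$ has multiplicity prime to $p$.*

*Proof.* We work over an algebraically closed field. Let $T_V\subset SL(V)$ be the diagonal torus, with Lie algebra $\mathfrak t$ and weights $\epsilon_i$ on $V$. Put
$$\Sigma=\{u\in O:y(u)\in\mathfrak t^{\rm reg}\}.$$

*Step 1: $\Sigma\to\mathfrak t^{\rm reg}$ is onto.* Let $\delta_i$, for $i\in\mathbb Z/p$, be the weights of $W$. For $p=2,3,5$ respectively, consider the long roots
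$$\epsilon_i+3\delta_i,\qquad\epsilon_i+2\delta_i,\qquad\epsilon_i+\delta_i+\delta_{i+1}.$$
In each case they form an extended Dynkin diagram of type $A_{p-1}$. In the corresponding subalgebra $\mathfrak{sl}_p$, the map $y$ kills the root vectors and sends the Cartan subalgebra onto $\mathfrak t$. The rank one nilpotent matrices of this $\mathfrak{sl}_p$ lie in $O$, and they have arbitrary traceless diagonals. This proves surjectivity. In particular $\Sigma\neq\emptyset$, so $\dim\Sigma\ge e-p(p-1)$.

*Step 2: a recursion.* Let $u\in\Sigma$, with $y(u)=\mathrm{diag}(y_1,\dots,y_p)$. Write $u=\sum u_Q$ over the nonempty subsets $Q\subset[p]=\{1,\dots,p\}$, where $u_Q$ has $T_V$-weight $\sum_{i\in Q}\epsilon_i$. Thus $u_{[p]}\in\mathfrak t\oplus\mathfrak{sl}(W)$ and $u_{\{i\}}=e_i\otimes w_i$.

Normalize the invariant form so that long roots have square length 2. Every $u\in O$ satisfies
$$[u,[u,h]]=-2(u,h)u\qquad(h\in\mathfrak g).$$
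Take $h=E_{ii}-E_{jj}\in\mathfrak t$ with $i\ne j$ in $Q$, and compare the components of the weight of $u_Q$. This gives
$$(y_j-y_i)\,u_Q=\sum_{\substack{Q=Q'\sqcup Q''\\ i\in Q',\ j\in Q''}}[u_{Q'},u_{Q''}].\tag{4}$$
Fix a choice of $i,j$ for each $Q$. Then (4) expresses $u_Q$ as a multilinear function of $(w_i)_{i\in Q}$, with coefficients regular on $\mathfrak t^{\rm reg}$.

The identity $(u_{[p]},E_{11}-E_{22})/(y_1-y_2)=1$ now becomes an equation
$$\Theta(y,w_1,\dots,w_p)=1,$$
where $\Theta$ is multilinear in the $w_i$ and $SL(W)$-invariant. In particular, each $w_i$ is nonzero.

The component $u_{\{i\}}$ is the top weight component of $u$ for the cocharacter $pE_{ii}-1$. So it lies in $O$. The components of $\mathbb P(O)^{T_V}$ are closed orbits of the centralizer $T_V\cdot SL(W)$. Hence $w_i\in Z^\times$.

*Step 3: a dimension count.* By (4), the map
$$\Sigma\to\{\Theta=1\}\subset\mathfrak t^{\rm reg}\times(Z^\times)^p$$
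is a closed immersion. The target is a $T_V$-torsor over an open subset of $\mathfrak t^{\rm reg}\times Z^p$. It is therefore smooth and irreducible, of dimension
$$2(p-1)+p\dim Z=4,\ 10,\ 38.$$
These numbers equal $e-p(p-1)$, so the map is an isomorphism. Letting $GL(V)$ act gives the open immersion, with $s=\Theta$ over $\mathfrak t^{\rm reg}$.

*Step 4: multiplicities.* By Step 1, $\Theta(y,\cdot)$ is never identically zero. So the multiplicities can be read on $Z^p$ for generic $y$.

- For $p=5$, the divisor has degree 1 on each Grassmannian, so it is reduced.
- For $p=3$, it has degree 2 on each $\mathbb P^2$, so its multiplicities are at most 2.
- For $p=2$, it is an invariant divisor of type $(3,3)$, so it is three times the diagonal. ∎

### Twisting

Let $A$ be a central division algebra of degree $p$ over a field $M$. The obstruction to lifting a pair of algebras $(A,A')$ along $H\to PGL(V)\times PGL(W)$ is $[A]+j[A']$, for an integer $j$ prime to $p$. Choose $A'$ of degree $p$ so that it vanishes, and choose a lift $\eta\in H^1(M,H)$.

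Over a splitting field of $A$, the class $\eta$ comes from the centre of $H$. This centre lies in $SL(V)$, so $\eta$ is trivial there.

Twisting by $\eta$ gives varieties $O_A$, $\mathcal W_A$ and
$$\mathcal X_A=GL_1(A)\times^{SL_1(A)}O_A\xrightarrow{\ s\ }\mathbb G_m.$$
The fibre over $s$ is the twist of $O_A$ by the $SL_1(A)$-torsor $\{\mathrm{Nrd}=s\}$. It is the twist of $O$ by another lift $\eta_s$ of $(A,A')$.

For $K\supset M$ and regular semisimple $y\in\mathfrak{sl}_1(A_K)$, the étale algebra $K[y]$ splits $A$. Hence
$$(\mathcal W_A)_y\cong R_{K[y]/K}Z^\times.\tag{5}$$
So $\mathcal W_A$ and $\mathcal X_A$ are rational, and in particular $\mathcal X_A(M)\neq\emptyset$. Replacing $\eta$ by some $\eta_s$, we assume that $O_A(M)\ne\emptyset$.

**Lemma 5.2.** *We have $O_A\cong O$. For every field $K\supset M$, the values of $s$ on $\mathcal X_A(K)$ are reduced norms of $A_K$.*

*Proof.* Suppose the fibre over $s$ has a $K$-point. Then the $\mathsf G$-torsor induced by $\eta_s$ reduces to the stabilizer of a highest root vector. It therefore reduces to the Levi factor of that stabilizer, which is $SL_2$, $Sp_6$ or the split simply connected $E_7$.

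In the first two cases the torsor is trivial. In the third, its Rost invariant is killed by 12. It is also killed by 5, since $\eta_s$ splits wherever $A$ does. So the torsor is trivial by (R).

Taking $s=1$ gives $O_A\cong O$. In general, we conclude that $\{\mathrm{Nrd}=s\}$ becomes trivial under the inclusion $SL_1(A)\subset{}^\eta\mathsf G$, which has Dynkin index 1. By (R) and (MS), $s$ is a reduced norm. ∎

**Proof of Theorem B.** We may assume that $A$ is a division algebra. The $SL_1(A)$-torsor $GL_1(A)\times O\to\mathcal X_A$ is the pullback of $\mathrm{Nrd}$ along $s$. By Lemma 5.2 it is trivial at the generic point. So $SL_1(A)\times\mathcal X_A$ is birational to the rational variety $GL_1(A)\times O$. Since $\mathcal X_A$ is rational, the theorem follows. ∎

The next computation was suggested by the motivic decomposition in [KM].

**Proposition 5.3.** *If $M$ is a finite extension of a closed field, then $\chi_M(\mathcal X_A)\ne\chi_M(\mathbb G_m\times O)$.*

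*Proof.* Write $\approx$ for equality up to an error of absolute value at most $|q|^{e-1}$.

The Picard group of the flag variety $\mathbb P(O)$ is generated by $\mathcal O(1)$. In particular it has exactly one Schubert divisor, so
$$\chi_M(\mathbb G_m\times O)\approx(q-1)^2(q^{e-1}+q^{e-2})\approx q^{e+1}-q^e.$$
We show that $\chi_M(\mathcal X_A)\approx q^{e+1}$.

Hyperplane sections of $\mathbb P(O)$ are integral, so $\{y=0\}$ has codimension at least 2 in $\mathcal X_A$. Every nonzero element of $\mathfrak{sl}_1(A)$ generates a field of degree $p$, and hence is regular semisimple. Lemmas 4.2 and 5.1 give
$$\chi_M(\mathcal X_A)\approx\chi_M(\mathcal W_A\setminus\{s=0\}).$$

The reduced divisor $\{s=0\}$ has no smooth rational point. Indeed, a transverse arc at such a point would give an $M((t))$-point of $\mathcal X_A$ with $\mathrm{ord}_t(s)$ prime to $p$. But reduced norms of $A((t))$ have order divisible by $p$, contradicting Lemma 5.2. Therefore $\chi_M(\mathcal X_A)\approx\chi_M(\mathcal W_A)$.

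Let $D\subset\mathfrak{sl}_1(A)$ be the regular semisimple locus, so that $\chi_M(D)=q^{p^2-1}-1$. Let $\tilde D\to D$ be the degree $p$ cover by eigenvalues. Its fibres over rational points are fields. Hence
$$Y\mapsto\chi_M\big(R_{\tilde D/D}(Y\times\tilde D)\big)$$
is additive, and it sends $\mathbb A^j$ to $\chi_M(D)q^{pj}$. The class $[Z^\times]$ is a monic polynomial $f(\mathbb L)$. By (5),
$$\chi_M(\mathcal W_A)=(q^{p^2-1}-1)f(q^p)\approx q^{e+1}.\qquad∎$$

## 6. Galois cohomology of closed fields

From now on, assume that $\mu_p\subset k$ for all $p\in S(G)$.

**Proposition 6.1.** *If $\Omega$ is closed and $p\in S(G)$, then $\mathrm{cd}_p\Omega\le1$.*

*Proof.* Say that $M/\Omega$ has *type* $\tau=(m_1,\dots,m_n)$ if it is a tower of extensions of degrees at most $m_1,\dots,m_n$. Type is preserved by taking a compositum with an extension of $\Omega$. Let $\mathbf P_i(\tau)$ be the statement:

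> For every closed $\Omega$ and every $M/\Omega$ of type $\tau$, all symbols in $H^i(M,\mathbb Z/p)$ vanish.

*(a) $\mathbf P_3(\emptyset)$ holds.* The standard inclusions $G_2\subset\mathrm{Spin}_n$ for $n\ge7$ and $G_2\subset F_4\subset E_6\subset E_7\subset E_8$ have Dynkin index 1. So $\mathsf G$ maps with index 1 to a simple factor $G'$ of $G$.

Let $A$ be a nonsplit symbol algebra over $\Omega$. Twisting by $\eta$ gives a homomorphism $SL_1(A)\to{}^\eta G'$ of index 1. Since $H^1(\Omega,{}^\eta G')\cong H^1(\Omega,G')=1$, (R) gives $(s)\cup[A]=0$ for all $s$.

*(b) $\mathbf P_3(\tau)$ implies $\mathbf P_2(\tau)$.* Suppose $A$ is a nonsplit symbol algebra over a field $M$ of type $\tau$. The families $\mathcal X_A$ and $\mathbb G_m\times O$ become isomorphic after pullback along $\mathrm{Nrd}:GL_1(A)\to\mathbb G_m$. By $\mathbf P_3(\tau)$ and (MS), the hypothesis of Lemma 4.2(3) holds. Its conclusion contradicts Proposition 5.3.

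*(c) $\mathbf P_2(\tau,m-1,m-1,m-1)$ implies $\mathbf P_3(\tau,m)$.* We follow Bass and Tate [BT]. Let $M=M_0(\alpha)$ have degree at most $m$ over a field $M_0$ of type $\tau$. The group $M^\times$ is generated by $M_0^\times$ and the values $f(\alpha)$ of monic irreducible polynomials of degree less than $[M:M_0]$.

Such a value is the norm of $\alpha-a$ from $M[a]/(f(a))$. Apply the projection formula three times. Every 3-symbol becomes a combination of corestrictions of symbols over fields $M_1(\alpha)$, where $M_1$ has type $(\tau,m-1,m-1,m-1)$. Each entry of these symbols lies in $M_1^\times$ or has the form $\alpha-a$ with $a\in M_1$.

For $a\ne b$, apply the Steinberg relation to
$$\frac{\alpha-a}{b-a}+\frac{\alpha-b}{a-b}=1.$$
Together with $(z,z)=(-1,z)$, this rewrites each such symbol as a combination of symbols having at least two entries in $M_1^\times$. These vanish by hypothesis.

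*(d) Induction.* We claim that $\mathbf P_2(\tau)$ implies $\mathbf P_2(\tau,m)$ for all $\tau$ and $m$. The case $m=1$ is trivial. For $m>1$, apply the case $m-1$ three times, then (c), then (b).

By (a) and (b), $\mathbf P_2(\emptyset)$ holds. So $\mathbf P_2(m)$ holds for every $m$. By (MS), $H^2(M,\mathbb Z/p)=0$ for every finite extension $M/\Omega$. ∎

Serre's Conjecture II is not available for $E_8$, so that case needs more information about $\Omega$.

**Proposition 6.2.** *Suppose $G$ has a factor $E_8$ and $\Omega$ is closed. Then every finite quotient of $\mathrm{Gal}(\bar\Omega/\Omega)$ has a normal subgroup of order prime to 30 whose quotient is a solvable $\{2,3,5\}$-group.*

*Proof.* Let $p\in\{2,3,5\}$, and let $\ell\ne p$ be prime. We claim that no finite extension $M/\Omega$ has a Galois extension with group
$$\Gamma=P\rtimes C_\ell,$$
where $P$ is an irreducible $\mathbb F_p[C_\ell]$-module of dimension at least 2.

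The claim suffices. By Frobenius's normal complement theorem, a finite group without a normal $p$-complement has a subquotient $P\rtimes C_\ell$ with nontrivial irreducible action. If $p$ is the smallest prime dividing its order, then $\ell>p$, which forces $\dim P\ge2$. So we can take normal complements for 2, 3 and 5 in turn.

*Isogenies.* Call an $M$-torus *admissible* if its $H^1$ over every extension field is $p$-primary. Quasi-trivial tori are admissible, and admissibility is preserved by $p$-power isogenies.

By Proposition 6.1, admissible tori have trivial $H^1$ over finite extensions of closed fields. By Lemma 4.2(3), $\chi_M$ is multiplicative on their torsors. The quasi-trivial torus attached to a finite Galois set has measure
$$\prod_{\text{orbits }o}(q^{|o|}-1)\ne0.$$
Every admissible torus embeds in a quasi-trivial one, so it also has nonzero measure.

For a finite $p$-subgroup $\Delta$ of an admissible torus $T_1$, put $b(\Delta)=\chi_M(T_1/\Delta)/\chi_M(T_1)$. This depends only on $\Delta$. Indeed, given a second embedding $\Delta\subset T_2$, the torus $(T_1\times T_2)/\Delta$ is a $T_2$-torsor over $T_1/\Delta$ and a $T_1$-torsor over $T_2/\Delta$. The function $b$ is multiplicative in exact sequences, and $b(\mu_p)=1$.

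Now suppose that a $\Gamma$-extension of $M$ exists.

*The field $\Phi$ has characteristic $p$.* A Sylow pro-$p$ subgroup of the absolute Galois group of $M$ is free by Proposition 6.1, and it has rank at least 2. So there are finite extensions $M_1/\Omega$ of arbitrarily large degree admitting a Galois extension with group $P_2=(\mathbb Z/p)^2$.

The lattices
$$\mathbb Z[P_2]\oplus\mathbb Z^p\quad\text{and}\quad\bigoplus_{[P_2:P']=p}\mathbb Z[P_2/P']$$
become isomorphic after inverting $p$. The kernel of a resulting isogeny has all composition factors equal to $\mu_p$. So the two tori have the same measure. With $z=\chi_{M_1}(\mathbb A^1)^{-1}$, this says
$$(1-z^{p^2})(1-z)^p=(1-z^p)^{p+1}.$$
The linear term gives $|p|\le|z|=2^{-[M_1:\Omega]}$. Hence $p=0$ in $\Phi$.

*The contradiction.* A simple $\mathbb F_p[\Gamma]$-module has the form $\mathbb Z[C_\ell]/\mathfrak p$. The ideal $\mathfrak p$ is invertible, so some power $\mathfrak p^h$ is principal. A generator defines an isogeny from the torus with character lattice $\mathbb Z[C_\ell]$ to itself. The character module of its kernel has $h$ composition factors, all equal to the given module. Therefore $b(\Delta)$ is a root of unity whenever the Galois action on the characters of $\Delta$ factors through $\Gamma$.

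Let $N$ be the augmentation submodule of $\mathbb Z[1/p][\Gamma/C_\ell]$. As a $P$-module it is a direct sum indexed by the hyperplanes of $P$, which $C_\ell$ permutes freely. So $N$ is induced from $P$, and $\mathrm{Ind}_P^\Gamma\mathrm{Res}_PN\cong N^\ell$. Consequently
$$\mathbb Z[\Gamma]\oplus\mathbb Z^\ell\quad\text{and}\quad\mathbb Z[\Gamma/P]\oplus\mathbb Z[\Gamma/C_\ell]^\ell$$
become isomorphic after inverting $p$. With $z=\chi_M(\mathbb A^1)^{-1}$, it follows that
$$\rho=\frac{(1-z^{\ell|P|})(1-z)^\ell}{(1-z^\ell)(1-z^{|P|})^\ell}$$
is a root of unity. Thus $\rho-1$ is algebraic over $\mathbb F_p$, and has absolute value 0 or 1. But $|\rho-1|=|\ell z|=|z|$ lies strictly between 0 and 1. This proves the claim. ∎

**Corollary 6.3.** *For every field $K\supset k$ and every $G$-bundle $E$ on $C_K$, the scheme of $B$-reductions of $E$ is a cover.*

*Proof.* A generic $B$-reduction extends over the curve, since $G/B$ is proper. So by Lemma 4.1 it suffices to show that $H^1(\Omega(C),G)=1$ for closed $\Omega$.

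By Proposition 6.1, $\mathrm{cd}_p\Omega(C)\le2$ for $p\in S(G)$. The groups $SL_n$ and $Sp_{2n}$ have no nontrivial torsors over fields. The spin groups are handled by (Sp), and $G_2,F_4,E_6,E_7$ by (R).

For $E_8$, Proposition 6.2 gives a prosolvable $\{2,3,5\}$-extension $\Omega_1/\Omega$ whose absolute Galois group has order prime to 30. Then $\mathrm{cd}_p\Omega_1(C)\le1$ for $p=2,3,5$. By the first part of (E), every $E_8$-torsor over $\Omega(C)$ splits over a finite tower of cyclic extensions of degrees 2, 3 and 5. The second part of (E) lets us descend this tower. ∎

## 7. Proof of Theorem A

Let $S\to\mathrm{Bun}_G$ be a morphism from a variety, and put
$$\delta_\lambda=\mathbb L^{-D_\lambda}[S\times_{\mathrm{Bun}_G}\mathcal A_\lambda]-c_\lambda\in\mathcal M_S.$$
By (1), $\delta_\lambda\in F_c$ for some $c$ independent of $\lambda$.

Fix $N$. Corollary 6.3 and spreading out give a finite expression
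$$1\equiv\sum_j\pm\,\mathbb L^{n_j}[S_j]\pmod{I+F_{-N}}\quad\text{in }\mathcal M_S,$$
where the bundle has a $B$-reduction over each $S_j$. Multiply by $\delta_\lambda$ and push forward to $k$. The terms on the right tend to zero by Proposition 3.4, and the error lies in $I+F_{c+\dim S-N}$. Since $N$ is arbitrary, the pushforward of $\delta_\lambda$ tends to zero in $\widehat{\mathcal M}^G_k$.

Now let $\mathfrak S\subset\mathrm{Bun}_G$ be a finite type open substack. Stratifying it by quotients $S/GL_n$ and using Proposition 3.5, we get
$$\mathbb L^{-D_\lambda}[\mathfrak S\times_{\mathrm{Bun}_G}\mathcal A_\lambda]\longrightarrow v^{-1}[\mathfrak S]\quad\text{in }\widehat{\mathcal M}^G_k.\tag{6}$$

Suppose the complement of $\mathfrak S$ has codimension at least $N$. Let $\mathrm{Bun}_B^\lambda$ be the stack of $B$-bundles of degree $-\lambda$. It has dimension $D_\lambda+r(g-1)$. For large $\lambda$ it is smooth over $\mathrm{Bun}_G$, because the bundle associated with $\mathrm{Lie}\,G/\mathrm{Lie}\,B$ is filtered by line bundles of degree greater than $2g-2$.

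The space $\mathcal A_\lambda$ is a $T$-torsor over a closed substack of $\mathrm{Bun}_B^\lambda$. So the part of $\mathcal A_\lambda$ lying outside $\mathfrak S$ has dimension at most $D_\lambda+rg-N$. Since $[\mathcal A_\lambda]=\mathbb L^{D_\lambda}$, the left side of (6) is congruent to 1 modulo $F_{rg-N}$.

Let $\lambda\to\infty$, and then let $\mathfrak S$ exhaust $\mathrm{Bun}_G$. We obtain $v^{-1}[\mathrm{Bun}_G]=1$. ∎
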